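\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{cite}
\title{The Ne\v{c}as inequality and the divergence equation on an
arbitrary domain: a geometric criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\Wo}{\mathring W}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\theoremstyle{plain}
\newtheorem{Trm}{Theorem}
\newtheorem{trma}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\renewcommand{\proofname}{\bf Proof}
\renewcommand{\thetrma}{\Alph{trma}}

\begin{document}
\maketitle

\section{Introduction}

Let $d\ge 2$, $1<p<\infty$, $p'=\frac{p}{p-1}$, and let $\Omega$ be a
bounded domain in $\R^d$. We write $|E|$ for the Lebesgue measure of a
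set $E$ and $\av{f}{E}$ for the mean value of $f$ over $E$. The space
$\Wo^1_p(\Omega)$ is the completion of the vector fields
$u\in C_0^\infty(\Omega;\R^d)$ in the norm $\|\nabla u\|_p$. For
$f\in L_{p'}(\Omega)$ we put
$$
\|\nabla f\|_{W^{-1}_{p'}(\Omega)}=\sup\Big\{\int_\Omega f\,\dv u\,dx:\
u\in \Wo^1_p(\Omega),\ \|\nabla u\|_p\le 1\Big\}.
$$
The Ne\v{c}as inequality is the embedding
\begin{align}
\label{necas} \|f-\av{f}{\Omega}\|_{L_{p'}(\Omega)}\le
C\|\nabla f\|_{W^{-1}_{p'}(\Omega)},\qquad f\in L_{p'}(\Omega).
\end{align}
By duality, it holds if and only if for every $\varphi\in L_p(\Omega)$
with $\av{\varphi}{\Omega}=0$ the problem
\begin{align}
\label{div} \dv u=\varphi,\qquad u\in \Wo^1_p(\Omega),\qquad
\|\nabla u\|_p\le C\|\varphi\|_p
\end{align}
has a solution. For $p=2$ this is the inf-sup
(Ladyzhenskaya -- Babu\v{s}ka -- Brezzi) condition, which provides a
square integrable pressure in the Stokes problem. It also implies Korn's
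inequality. See \cite{ad_book, cd} for these connections.

Ne\v{c}as \cite{necas} proved (\ref{necas}) for Lipschitz domains, and
Bogovskii \cite{bog} solved (\ref{div}) on them by an explicit integral
operator. An outward cusp destroys the inequality; this goes back to
Friedrichs \cite{fried}. Acosta, Dur\'an and Muschietti \cite{adm} solved
(\ref{div}) on all John domains. For simply connected plane domains the
John condition is also necessary. This was shown in \cite{adm} for $p<2$,
and by Jiang, Kauranen and Koskela \cite{jkk} for all $p$. The paper
\cite{jkk} also treats $d>2$ under additional assumptions on the domain.

The problem is closely related to embeddings of Sobolev classes whose
weights depend on the distance to the boundary. On a John domain,
Vasil'eva \cite{vas} obtained such embeddings, including some limiting
cases, for weights depending on the distance to an $h$-set in
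$\partial\Omega$. Her proof uses a Hardy-type inequality on a tree of
Whitney cubes. The limiting first-order embedding for the distance to the
whole boundary is
\begin{align}
\label{ip} \|f-\av{f}{\Omega}\|_{L_{p'}(\Omega)}\le
C\|{\rm dist}(\cdot,\partial\Omega)\,\nabla f\|_{L_{p'}(\Omega)}.
\end{align}
It is valid on John domains \cite{hurri}, and it implies (\ref{necas}).
The converse implication holds if the Hardy inequality holds in
$\Wo^1_p(\Omega)$; see \cite{dmrt, duran, jkk, ad_book}. The Hardy
inequality is always true for $p>d$ \cite{lewis}.

For $p\le d$, and in particular for $p=2$, neither the John condition nor
(\ref{ip}) is necessary. A flow can pass through a cloud of small
obstacles at a low cost, although all Whitney cubes in the cloud are
tiny. This effect is well understood for separated holes of a regular
shape \cite{allaire, dfl}. As far as we know, the domains satisfying
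(\ref{necas}) have not been characterized in general.

In this paper we characterize them for all $d$ and $p$, with no
assumptions on the topology of $\Omega$ or on its boundary. Cubes are
closed and have edges parallel to the axes; $\ell(Q)$ is the side length
of $Q$, and $tQ$ is the concentric cube with side length $t\ell(Q)$.

\begin{Def}
\label{perm} For a cube $Q\subset\R^d$ put
$$
c_p(Q)=\inf_\eta\ \ell(Q)\av{|\nabla\eta|^p}{2Q}^{1/p},
$$
where $\eta$ runs over the Lipschitz functions that vanish outside $2Q$
and equal $1$ in a neighbourhood of $Q\setminus\Omega$. The cube $Q$ is
called $\varepsilon$-permeable if $c_p(Q)<\varepsilon$.
\end{Def}
Thus $c_p(Q)^p$ is the normalized $p$-capacity of $Q\setminus\Omega$ in
$2Q$. By truncation we may always take $0\le\eta\le 1$.

\begin{Def}
A measurable set $A\subset\Omega$ is said to $\sigma$-split a cube $Q$ if
$$
|Q\cap A|\ge\sigma|Q|,\qquad |Q\cap(\Omega\setminus A)|\ge\sigma|Q|.
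$$
We denote by $U_{p,\varepsilon,\sigma}(A)$ the union of the interiors of
all $\varepsilon$-permeable cubes that are $\sigma$-split by $A$.
\end{Def}

\begin{Trm}
\label{main} Let $0<\sigma\le\frac14$ and
$0<\varepsilon\le\varepsilon_0(\sigma):=\dfrac{\sigma^2}{24d\cdot 2^d}$.
The following assertions are equivalent.
\begin{enumerate}
\item The inequality (\ref{necas}) holds with some $C$.
\item There is $C$ such that (\ref{div}) is solvable for all
$\varphi\in L_p(\Omega)$ with zero mean.
\item There is $C$ such that (\ref{div}) is solvable for all measurable
$\varphi$ with zero mean that take only two values.
\item There is $C$ such that
\begin{align}
\label{iso} |A|\le C\,|U_{p,\varepsilon,\sigma}(A)|\quad
\text{for all measurable } A\subset\Omega \text{ with }
|A|\le \tfrac12|\Omega|.
\end{align}
\end{enumerate}
Each of the four constants can be bounded in terms of any other one and
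of $d$, $p$, $\sigma$, $\varepsilon$.
\end{Trm}

The condition (\ref{iso}) is an isoperimetric inequality. The perimeter of
$A$ is replaced by the volume of the permeable cubes that lie across the
boundary of $A$. The exponent enters only through the capacity, and this
has the following consequences.

\begin{Cor}
\label{cor_p} If assertion 2 of Theorem \ref{main} holds for an exponent
$p$, then it holds for every exponent in $(1,p)$, and Korn's inequality
holds in $L_q(\Omega)$ for all $q\in[p',\infty)$. If it holds for some
$p>d$, then it holds for all $p\in(1,\infty)$.
\end{Cor}

For each $p_0\in(1,d]$ there is a domain whose set of admissible exponents
is exactly $(1,p_0]$; see the end of Section 6.

\begin{Cor}
\label{cor_lip} For each $p$, the class of domains satisfying
(\ref{necas}) is invariant under bi-Lipschitz homeomorphisms of $\R^d$.
\end{Cor}

A change of variables in (\ref{div}) does not give Corollary
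\ref{cor_lip}, because the Piola transform of a bi-Lipschitz mapping does
not preserve $W^1_p$.

\begin{Rem}
For $p>d$ and small $\varepsilon$, the permeable cubes are just the cubes
contained in $\Omega$. In this range Theorem \ref{main} is close to the
known equivalence of (\ref{necas}) and (\ref{ip}). Its main content is the
range $p\le d$.
\end{Rem}

Sections 2 and 3 contain the notation and auxiliary facts. Section 4 is
the central step. There we subtract a solenoidal field from a given field
so that the difference becomes uniformly small on a thin obstacle of
arbitrary shape. This is done by a recursion on a tree of cubes. In
Section 5 we use the construction to estimate the oscillations of $f$ on
permeable cubes; the resulting Theorem \ref{sharp} holds on every bounded
domain. Theorem \ref{main} and its corollaries are proved in Section 6.

Several of our tools are classical. Cubes in which the complement of a
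domain has small capacity go back to Molchanov and Maz'ya, and the passage
between isoperimetric and integral inequalities is due to Maz'ya and to
Federer and Fleming; see \cite{mazya}. Oscillations defined by quantiles
were used by John and by Str\"omberg \cite{strom}. On John domains,
Diening, R\r{u}\v{z}i\v{c}ka and Schumacher \cite{drs} derived both
(\ref{necas}) and a Fefferman -- Stein inequality for interior cubes from
one decomposition theorem. Solenoidal corrections around separated holes
appear in the restriction operators of homogenization theory
\cite{allaire, dfl}.

\section{Notation}
We write $Q(x,t)$ for the cube with center $x$ and side length $t$, $x_Q$
for the center of $Q$, and ${\bf 1}_E$ for the indicator of $E$. Dyadic
cubes are the cubes $2^k(m+[0,1]^d)$, $k\in\Z$, $m\in\Z^d$. We put
$$
Mh(x)=\sup_{Q\ni x}\av{|h|}{Q},\qquad M_th=(M|h|^t)^{1/t}.
$$

The notation $X\lesssim Y$ means that $X\le CY$ with $C$ depending only on
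$d$, $p$, $\sigma$. Further parameters on which the constant may depend
are written under the sign. We write $X\asymp Y$ if
$X\lesssim Y\lesssim X$. A small parameter $\delta$ appears in Sections 4
and 5, and $C_\delta$ denotes constants that may also depend on $\delta$.

We fix numbers $s$, $s_1$, depending only on $d$ and $p$, such that
$$
1<s<s_1<\min\Big\{p,\ p',\ \frac{d}{d-1}\Big\}.
$$
Then $s'>\max\{p,d\}$. We put $\alpha=1-d/s'\in(0,1)$.

A {\it majorant} is a function $g=M_{s_1}g_0$, where $g_0$ is bounded,
has compact support and is not zero almost everywhere. A majorant is
bounded, positive and lower semicontinuous, $g\ge|g_0|$ a.e., and
$\|g\|_p\lesssim\|g_0\|_p$. We set
$$
g_Q=\inf_Q g,\qquad g(x,t)=g_{Q(x,t)},\qquad
I(x,\lambda)=\int_0^\lambda g(x,t)\,dt.
$$
The function $g(x,t)$ is non-increasing in $t$ and does not exceed $g(x)$.

\section{Preliminary results}
We shall use the theorems of Bogovskii \cite{bog}, of Coifman and Rochberg
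\cite{cr}, and of Whitney (see \cite[Chapter VI]{stein}).

\begin{trma}
\label{bog} Let $1<t<\infty$, let $K$ be a cube, and let
$\varphi\in L_t(K)$ have zero mean. There is
$u\in\Wo^1_t({\rm int}\,K)$ with $\dv u=\varphi$ and
$\|\nabla u\|_t\le C(d,t)\|\varphi\|_t$.
\end{trma}

\begin{trma}
\label{coif} Let $0<\theta<1$ and $h\in L_1(\R^d)$. Then
$\av{(Mh)^\theta}{Q}\le C(d,\theta)\inf_Q(Mh)^\theta$ for every cube $Q$.
\end{trma}

\begin{trma}
\label{whit} A bounded open set $U$ is a union of non-overlapping cubes
$W$ with $\ell(W)\asymp{\rm dist}(W,\R^d\setminus U)$. There are
non-negative functions $\psi_W\in C_0^\infty(U)$, supported in $2W$, such
that $\sum_W\psi_W=1$ on $U$ and $|\nabla\psi_W|\lesssim\ell(W)^{-1}$.
Each $W$ meets the supports of boundedly many $\psi_{W'}$, and for these
$\ell(W')\asymp\ell(W)$. All constants depend only on $d$.
\end{trma}

\begin{Lem}
\label{cap} Let $Q$ be a cube. Then
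\begin{enumerate}
\item $|Q\setminus\Omega|\le 2^dc_p(Q)|Q|$;
\item if $Q'\subset Q$ and $\ell(Q')\ge t\ell(Q)$, then
$c_p(Q')\underset{t}{\lesssim}c_p(Q)$;
\item $c_p(Q)\av{|u|}{2Q}\lesssim\ell(Q)\av{|\nabla u|^p}{2Q}^{1/p}$ for
$u\in C_0^\infty(\Omega;\R^d)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\eta$ be as in Definition \ref{perm}. Integrating the inequality
$\eta\le\int_\R|\partial_1\eta|\,dx_1$ over $Q$, we get
$|Q\setminus\Omega|\le\ell(Q)\int|\nabla\eta|\,dx$, and assertion 1
follows. For assertion 2, multiply $\eta$ by a standard cut-off function
supported in $2Q'$ and use $\|\eta\|_p\lesssim\ell(Q)\|\nabla\eta\|_p$.
For assertion 3, take $\eta=\phi\,(1-|u|/\av{|u|}{2Q})$, where $\phi$ is
a standard cut-off function equal to $1$ near $Q$ and supported in $2Q$,
and apply the Poincar\'e inequality on $2Q$.
\end{proof}

In particular,
\begin{align}
\label{34} |Q\cap\Omega|\ge\tfrac34|Q|\quad\text{if $Q$ is
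$\varepsilon_0(\sigma)$-permeable}.
\end{align}

Let $g$ be a majorant. By Theorem \ref{coif},
$\av{g^s}{Q}\lesssim g_Q^s$. Hence $\av{g}{Q}\lesssim g_Q$, and for any
non-overlapping cubes $R\subset Q$
\begin{align}
\label{pack} \sum_R g_R^s|R|\lesssim g_Q^s|Q|.
\end{align}
For a single cube $R\subset Q$ this gives
\begin{align}
\label{doub} g_Q\le g_R\lesssim(\ell(Q)/\ell(R))^dg_Q.
\end{align}
Consequently, $g_Q\asymp g_{Q'}$ whenever $\ell(Q)\asymp\ell(Q')$ and
${\rm dist}(Q,Q')\lesssim\ell(Q)$. We use this fact without further
comment.

\begin{Lem}
\label{pot} There is $C_0=C_0(d,p)\ge1$ such that the following holds for
every majorant $g$ and every cube $K$ with side length $\lambda$.
\begin{enumerate}
\item If $\zeta$ is Lipschitz and $|\nabla\zeta|\le g$ a.e., then
$|\zeta(x)-\av{\zeta}{K}|\le C_0I(x,\lambda)$ for $x\in5K$.
\item There is a Lipschitz function $J$ on $9K$ such that
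$|\nabla J|\lesssim g$ a.e. and
$\frac12I(x,\lambda)\le J(x)\le C_0I(x,\lambda)$ for $x\in5K$.
\end{enumerate}
\end{Lem}
\begin{proof}
Splitting $9K$ into dyadic annuli around $x\in 5K$ and using
$\av{g}{Q}\lesssim g_Q$, we obtain
\begin{align}
\label{riesz} \int_{9K}g(y)|x-y|^{1-d}\,dy\lesssim I(x,\lambda).
\end{align}
Assertion 1 now follows from the usual pointwise estimate of
$\zeta-\av{\zeta}{K}$ by the Riesz potential of $|\nabla\zeta|$.

Let $J(x)$ be the infimum of the integrals of $g$, with respect to arc
length, over rectifiable curves that join $x$ to $\partial(9K)$. Then
$|J(x)-J(y)|$ does not exceed the integral of $g$ over the segment
$[x,y]$. Hence $J$ is Lipschitz and $|\partial_iJ|\le g$ a.e. A curve
starting at $x\in5K$ has length at least $\lambda$, and its point with arc
length parameter $t$ lies in $Q(x,2t)$. Therefore
$J(x)\ge\int_0^\lambda g(x,2t)\,dt\ge\frac12I(x,\lambda)$. The upper
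estimate follows from (\ref{riesz}) by averaging over the rays from $x$.
\end{proof}

Let $L=2^l$, where $l\ge2$ is an integer. For a dyadic cube $R$, let
$\hat R\supset R$ be the dyadic cube with $\ell(\hat R)=L\ell(R)$. We call
$R$ {\it heavy} if $g_R\ge\frac L2g_{\hat R}$, and we put
$$
g^*=g+\sum_{R\text{ is heavy}}g_R{\bf 1}_{3\hat R}.
$$

\begin{Lem}
\label{gstar} We have $\|g^*\|_p\underset{L}{\lesssim}\|g\|_p$.
\end{Lem}
\begin{proof}
Suppose that $R$ is heavy, $R'\supsetneq R$ is dyadic, and
$\ell(R')/\ell(R)$ is a power of $L$. Then $g_R\ge2g_{\hat R}\ge2g_{R'}$.
Dividing the generations of dyadic cubes into $l$ residue classes, we get
$\sum g_R{\bf 1}_R\le2lg$ a.e., where the sum is over heavy cubes. For
$h\ge0$ it follows that
$$
\sum g_R\int_{3\hat R}h\,dx\le(3L)^d\sum g_R\int_RMh\,dx\le
2l(3L)^d\|g\|_p\|Mh\|_{p'}.
$$
It remains to use the maximal theorem and duality.
\end{proof}

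\section{Construction of the solenoidal correction}

\begin{Lem}
\label{key} For every $\delta\in(0,1)$ there are $L=2^l$ and $\kappa>0$,
depending only on $d$, $p$, $\delta$, with the following property. Let $g$
be a majorant, let $K$ be a dyadic cube with side length $\lambda$, and
let $z$ be a number such that $\lambda g_K\le\kappa z$. Suppose that a
field $u:\R^d\to\R^d$ vanishes outside $3K$ and
$$
|u(x)|\le1,\qquad |u(x)-u(y)|\le(|x-y|/\lambda)^\alpha,\qquad
x,y\in\R^d.
$$
Then there is a continuous field $w\in W^1_p(\R^d;\R^d)$, vanishing
outside $5K$, such that
$$
\dv w=0,\qquad |\nabla w|\le C_\delta z^{-1}g^*\ \text{ a.e.},
$$
$$
|u(x)-w(x)|\le\delta\quad\text{whenever}\quad I(x,\lambda)\ge z.
$$
\end{Lem}
\begin{proof}
We first choose $L$ large, depending on $\delta$, and set $\tau=L^{-2d}$.
Then we choose a large number $\Lambda$, and finally a small $\kappa$. The
constants in the sign $\lesssim$ do not depend on these parameters.

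{\bf Step 1. The elementary fields.} Let $\theta:[0,\infty)\to[0,1]$ be a
fixed smooth function, equal to $1$ on $[0,\frac14]$ and to $0$ on
$[\frac12,\infty)$. Put
$$
\psi_0(r)=(1+r^2)^{-(d-1)/2},\qquad \psi(r)=\psi_0(r)\theta(r/L).
$$
For $y\in\R^d$ and $r=|y|$, define the symmetric matrix ${\sf S}(y)$ by
$$
{\sf S}(y)e=\Big(\psi(r)+\frac{r\psi'(r)}{d-1}\Big)e-
\frac{\psi'(r)}{(d-1)r}\,(e\cdot y)\,y,\qquad e\in\R^d.
$$
The function ${\sf S}$ is smooth and vanishes for $r\ge L/2$, and
$|{\sf S}|+|\nabla{\sf S}|\lesssim1$. For a constant vector $e$,
$$
\dv({\sf S}e)=\frac{e\cdot y}{(d-1)r}
\big(d\,\psi'+r\psi''-(r\psi''-\psi')-(d+1)\psi'\big)=0.
$$

The matrix obtained from $\psi_0$ in place of $\psi$ has the eigenvalue
$\psi_0(r)$ in the direction of $y$ and the eigenvalue
$\psi_0(r)/(1+r^2)$ in the orthogonal directions. Let ${\sf S}^+(y)$ be
this matrix multiplied by $\theta(r/L)$. The difference
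${\sf S}-{\sf S}^+$ consists of the terms containing $\theta'$. Hence, for
$L\ge2\sqrt d$ and some $c=c(d)>0$,
\begin{align}
\label{matr} 0\le{\sf S}^+\le{\rm Id},\qquad
{\sf S}^+\ge c\,{\rm Id}\ \text{ on }Q(0,1),\qquad
|{\sf S}-{\sf S}^+|\lesssim L^{1-d}.
\end{align}
For a cube $R$ we write ${\sf S}_R(x)={\sf S}((x-x_R)/\ell(R))$, and
similarly for ${\sf S}^+_R$.

{\bf Step 2. The active cubes.} For $k\ge0$, dyadic cubes with side length
$\lambda_k=L^{-k}\lambda$ will be called cubes of level $k$. For such a
cube $R$ put
$$
\mu_R=\Lambda\lambda_kg_R/z,\qquad t_R=\min\{\mu_R,\tau\}.
$$
Let $T_R$ be the sum of $t_{R'}$ over the cubes $R'\supset R$ of levels
$0,\dots,k$. A cube $R$ of level $k\ge1$ is called {\it active} if it is
heavy and $T_{\hat R}\le l^2$.

Fix $x\in\R^d$ and cubes $R_0\supset R_1\supset\dots$ of levels
$0,1,\dots$ that contain $x$. Write $\mu_k=\mu_{R_k}$ and $t_k=t_{R_k}$.
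Let $b_k(x)$ be the sum of $t_R$ over the active cubes $R$ of level $k$
with $x\in3\hat R$. We claim that
\begin{align}
\label{bk} b_k(x)\lesssim L^{d-s}t_{k-1}\le L^{-d},\qquad
\sum_{k\ge1}b_k(x)\lesssim L^{d-s}l^2.
\end{align}

Indeed, let $P$ be a cube of level $k-1$. By (\ref{pack}), the number of
heavy cubes $R$ with $\hat R=P$ is $\lesssim L^{d-s}$, and over these
cubes
$$
\sum g_R\le(Lg_P/2)^{1-s}\sum g_R^s\lesssim L^{d+1-s}g_P.
$$
Hence $\sum t_R\lesssim L^{d-s}\min\{\tau,\mu_P\}=L^{d-s}t_P$. There are
boundedly many $P$ with $x\in3P$. For each of them and each $j\le k-1$,
the cube of level $j$ containing $P$ lies at distance $\lesssim\lambda_j$
from $R_j$. Therefore $t_P\asymp t_{k-1}$ and
$T_P\asymp t_0+\dots+t_{k-1}$. This proves the first estimate in
(\ref{bk}). It also shows that $b_k(x)\ne0$ implies
$t_0+\dots+t_{k-1}\lesssim l^2$, and the second estimate follows.

{\bf Step 3. The recursion.} Put $u_0=u$ and
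$$
u_k(x)=u_{k-1}(x)-\sum_R t_R\,{\sf S}_R(x)\,u_{k-1}(x_R),\qquad k\ge1,
$$
where the sum is over the active cubes of level $k$. The function
${\sf S}_R$ is supported in the ball $|x-x_R|\le\lambda_{k-1}/2$, which
lies in $3\hat R$. Since $\sum_{k\ge1}\lambda_{k-1}/2<\lambda$, all $u_k$
vanish outside $5K$. Each difference $u_k-u_{k-1}$ is smooth and
solenoidal.

We prove by induction that $|u_k|\le2$. Suppose that this holds for all
indices less than $k$. By (\ref{bk}),
$|\nabla(u_j-u_{j-1})|\lesssim L^{-d}/\lambda_j$ for $1\le j<k$. Hence
\begin{align}
\label{oscu} |u_{k-1}(x)-u_{k-1}(x_R)|\lesssim
L^{-\alpha(k-1)}+L^{-d}\quad\text{if}\quad |x-x_R|\le\lambda_{k-1}/2.
\end{align}
Write
\begin{align*}
u_k(x)={}&\Big({\rm Id}-\sum_Rt_R{\sf S}^+_R(x)\Big)u_{k-1}(x)
-\sum_Rt_R({\sf S}_R-{\sf S}^+_R)(x)\,u_{k-1}(x)\\
&+\sum_Rt_R{\sf S}_R(x)\big(u_{k-1}(x)-u_{k-1}(x_R)\big).
\end{align*}
Let $t_k^*=t_k$ if $R_k$ is active, and $t_k^*=0$ otherwise. For large $L$
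we have $b_k(x)\le1$. By (\ref{matr}), the eigenvalues of the symmetric
matrix in the first term then lie in $[0,1-ct_k^*]$. Thus
\begin{align}
\label{rec} |u_k(x)|\le(1-ct^*_k)|u_{k-1}(x)|+\rho_k,\qquad
0\le\rho_k\lesssim b_k(x)\big(L^{1-d}+L^{-\alpha(k-1)}\big).
\end{align}
Since $s>1$, it follows from (\ref{bk}) that, uniformly in $k$,
$$
\rho_1+\dots+\rho_k\lesssim L^{1-s}l^2+L^{-d}\to0\quad\text{as }
L\to\infty.
$$
We take $L$ so large that this sum is at most $\delta/2$. Then
$|u_k|\le1+\delta/2$, and the induction is complete.

The majorant is bounded, so $t_k$ decreases geometrically, uniformly in
$x$. By (\ref{bk}), the fields $u_k$ converge uniformly to a field
$u_\infty$. Since $t_R\le\Lambda\ell(R)g_R/z$, we also have
$$
\sum_k|\nabla(u_k-u_{k-1})|\lesssim\Lambda z^{-1}g^*\in L_p(\R^d).
$$
Therefore $w=u-u_\infty$ is solenoidal and satisfies the required gradient
estimate. By (\ref{rec}),
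\begin{align}
\label{decay} |u(x)-w(x)|\le\exp\Big(-c\sum_{k\ge1}t_k^*\Big)+\frac\delta2.
\end{align}

{\bf Step 4. The total damping.} It remains to consider $x\in5K$ with
$I(x,\lambda)\ge z$. We have
$$
I(x,\lambda)\le\sum_{k\ge1}\lambda_{k-1}g(x,\lambda_k)\lesssim
L\sum_{k\ge1}\lambda_kg_{R_k},
$$
and so $\sum_k\mu_k\gtrsim\Lambda/L$. By (\ref{doub}),
$\mu_k\le L^d\mu_{k-1}$ for large $L$. Also
$\mu_0\lesssim\Lambda\kappa$. Whatever $\Lambda$ is chosen, we take
$\kappa$ so small that $\mu_0\le\tau$.

Suppose that $\sum_kt_k\le l^2$. Then $\mu_k>\tau$ for at most $l^2/\tau$
indices. Hence $\mu_k\le L^{dl^2/\tau}t_k$ for all $k$, and
$\sum_k\mu_k\le L^{dl^2/\tau}l^2$. This is impossible if $\Lambda$ is
large enough, and we fix such a $\Lambda$.

Thus there is a least $m$ with $t_0+\dots+t_m>l^2$. For $1\le k\le m$, the
cube $R_k$ is active if and only if it is heavy. Consider the increasing
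function
$$
\Psi(\mu)=\sum_{j\ge0}\min\{2^{-j}\mu,\tau\}.
$$
If $R_k$ is not heavy, then $\mu_k<\mu_{k-1}/2$, and
$$
\Psi(\mu_k)\le\Psi(\mu_{k-1})-t_{k-1}\le\Psi(\mu_{k-1})-t_k.
$$
If $R_k$ is heavy, then
$$
\Psi(\mu_k)\le dl\,t_k+\Psi(L^{-d}\mu_k)\le dl\,t_k+\Psi(\mu_{k-1}).
$$
Summing over $1\le k\le m$ and using $t_0+\Psi(\mu_0)\le3\tau$, we obtain
$$
l^2<t_0+\dots+t_m\le3\tau+(dl+1)\sum_{k=1}^mt_k^*.
$$
Hence $\sum_kt_k^*\ge l/(2d)$. For large $l$, (\ref{decay}) gives
$|u(x)-w(x)|\le\delta$.
\end{proof}

\section{Estimates of the oscillation on permeable cubes}
Fix $0<\sigma\le\frac14$ and put
$$
\nu=\sigma^2/12,\qquad
\varepsilon_0=\varepsilon_0(\sigma)=\frac{\nu}{2^{d+1}d}.
$$
Let $f\in L_{p'}(\Omega)$. For an $\varepsilon_0$-permeable cube $Q$ set
\begin{align*}
f_Q^+&=\sup\{t:\ |\{x\in Q\cap\Omega:\ f(x)\ge t\}|\ge\sigma|Q|\},\\
f_Q^-&=\inf\{t:\ |\{x\in Q\cap\Omega:\ f(x)\le t\}|\ge\sigma|Q|\}.
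\end{align*}
In $Q\cap\Omega$, each of the sets $\{f\ge f_Q^+\}$, $\{f\le f_Q^-\}$ has
measure at least $\sigma|Q|$, and each of the sets $\{f>f_Q^+\}$,
$\{f<f_Q^-\}$ has measure at most $\sigma|Q|$. By (\ref{34}),
\begin{align}
\label{mid} |\{x\in Q\cap\Omega:\ f_Q^-\le f(x)\le f_Q^+\}|\ge|Q|/4.
\end{align}
We define
$$
\omega_Q=f_Q^+-f_Q^-\ge0,\qquad
f^\#(x)=\sup\{\omega_Q:\ x\in{\rm int}\,Q,\ c_p(Q)<\varepsilon_0\},
$$
where $\sup\varnothing=0$.

\begin{Trm}
\label{sharp} For every $\delta\in(0,1)$ there is
$C_\delta=C(d,p,\sigma,\delta)$ such that for every bounded domain
$\Omega$ and every $f\in L_{p'}(\Omega)$
$$
\|f^\#\|_{L_{p'}(\R^d)}\le C_\delta\|\nabla f\|_{W^{-1}_{p'}(\Omega)}
+\delta\|f\|_{L_{p'}(\Omega)}.
$$
\end{Trm}
It is essential that $\varepsilon_0$ does not depend on $\delta$.

By the Hahn -- Banach theorem, there is a matrix-valued function $G$ with
$\|G\|_{p'}=\|\nabla f\|_{W^{-1}_{p'}(\Omega)}$ such that
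\begin{align}
\label{G} \int_\Omega f\,\dv v\,dx=\int_\Omega G\cdot\nabla v\,dx,\qquad
v\in\Wo^1_p(\Omega).
\end{align}
We extend $G$ by zero to $\R^d$.

In the next two lemmas, $\zeta\ge0$ is a Lipschitz function with compact
support in $\Omega$, and $g$ is a majorant with $|\nabla\zeta|\le g$ a.e.
We take $L$ and $\kappa$ from Lemma \ref{key}; the number $\kappa$ may be
decreased. We put
$$
\Theta=C_\delta|G|g^*+\delta|f|g
$$
with a sufficiently large $C_\delta$. For a dyadic cube $K$ with side
length $\lambda$ and $\av{\zeta}{K}>0$, let
$$
z_K=\frac{\av{\zeta}{K}}{8C_0^2},\qquad
S_K=\{x\in5K:\ I(x,\lambda)\le4C_0z_K\}.
$$
By Lemma \ref{pot},
\begin{align}
\label{zeta} \tfrac12\av{\zeta}{K}\le\zeta\le\tfrac32\av{\zeta}{K}
\quad\text{on }S_K.
\end{align}
In particular, the closure of $S_K$ lies in $\Omega$.

\begin{Lem}
\label{small} Let $K$ be a dyadic cube with side length $\lambda$ and
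$\lambda g_K\le\kappa z_K$. There is a segment $\Delta_K\subset\R$ such
that $x\in\Omega$ and $f(x)\in\Delta_K$ for all $x\in3K$ outside a set of
measure at most $3\nu|K|$. Its length $e_K$ satisfies
\begin{align}
\label{ek} \lambda^de_K\lesssim\int_KM_sG\,dx+
\lambda\int_{S_K}\frac{\Theta}{\zeta}\,dx.
\end{align}
\end{Lem}
\begin{proof}
Write $z=z_K$ and $F=\{x\in3K:\ I(x,\lambda)\le z\}\subset S_K$. We have
$$
\int_{3K}I(x,\lambda)\,dx\le\lambda\int_{3K}g\,dx\lesssim\kappa z|K|.
$$
Hence $|3K\setminus F|\le\nu|K|$ if $\kappa$ is small enough. Choose
disjoint sets $B_+,B_-\subset F$, each of measure $\nu|K|$, and a segment
$\Delta_K=[m_-,m_+]$ such that
$$
f\ge m_+\ \text{on }B_+,\qquad f\le m_-\ \text{on }B_-,\qquad
f\in\Delta_K\ \text{a.e. on }F\setminus(B_+\cup B_-).
$$
It remains to estimate $e_K=m_+-m_-$.

By Theorem \ref{bog}, there is $u\in\Wo^1_{s'}({\rm int}\,3K)$ with
$$
\dv u={\bf 1}_{B_+}-{\bf 1}_{B_-},\qquad
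\|\nabla u\|_{s'}\lesssim|K|^{1/s'}.
$$
By Morrey's inequality, Lemma \ref{key} applies to $u/(C\lambda)$ with
some $C=C(d,p)$. We obtain a solenoidal field $w$, vanishing outside $5K$,
such that
$$
|\nabla w|\le C_\delta\lambda z^{-1}g^*,\qquad
|u-w|\lesssim\delta\lambda\ \text{ where }\ I(\cdot,\lambda)\ge z.
$$

Let $J$ be as in Lemma \ref{pot}, and put
$$
\chi=\min\Big\{1,\ \Big(2-\frac{J}{C_0z}\Big)_+\Big\},\qquad
v=\chi\,(u-w).
$$
On $5K$ we have $\chi=1$ where $I(\cdot,\lambda)\le z$, and $\chi=0$
outside $S_K$. The gradient of $\chi$ vanishes a.e. on these two sets, and
$|\nabla\chi|\lesssim g/z$. Thus $v$, extended by zero, belongs to
$\Wo^1_p(\Omega)$, and almost everywhere
$$
|\dv v-({\bf 1}_{B_+}-{\bf 1}_{B_-})|=|\nabla\chi\cdot(u-w)|\lesssim
\delta\lambda z^{-1}g\,{\bf 1}_{S_K},
$$
$$
|\nabla v|\le|\nabla u|+C_\delta\lambda z^{-1}g^*\,{\bf 1}_{S_K}.
$$
Substituting $v$ into (\ref{G}) and using (\ref{zeta}), we get
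$$
\nu|K|e_K\le\int f({\bf 1}_{B_+}-{\bf 1}_{B_-})\,dx\lesssim
\int_{3K}|G||\nabla u|\,dx+\lambda\int_{S_K}\frac{\Theta}{\zeta}\,dx.
$$
By H\"older's inequality, the first integral on the right is
$\lesssim|K|\av{|G|^s}{3K}^{1/s}\le\int_KM_sG\,dx$.
\end{proof}

Next we pass from small cubes to a permeable cube. To this end we join two
points of the cube by a broken line that avoids the large obstacles.

\begin{Lem}
\label{rows} Let $Q$ be an $\varepsilon_0$-permeable cube with side length
$\ell$. Let $\eta$ be as in Definition \ref{perm}, with $0\le\eta\le1$ and
$\ell\av{|\nabla\eta|^p}{2Q}^{1/p}<\varepsilon_0$. Suppose that for some
$a>0$ and $B\ge1$
$$
\zeta\ge a\ell(1-\eta)\ \text{ on }\ \Big(1-\frac{\nu}{2d}\Big)Q,\qquad
g_Q\le Ba.
$$
Then there are a measurable set $S(Q)\subset Q\cap\{\zeta>0\}$ and a
number $N$, depending only on $d$, $p$, $\sigma$, $\delta$, $B$, such that
\begin{align}
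\label{SQ} I(x,\ell)\lesssim B\zeta(x),\qquad x\in S(Q),
\end{align}
\begin{align}
\label{omQ} \ell^{d-1}\omega_Q\lesssim\frac N\ell\int_QM_sG\,dx+
\int_{S(Q)}\frac\Theta\zeta\,dx.
\end{align}
\end{Lem}
\begin{proof}
Let $\lambda$ be the power of $2$ with $\ell/(2N)<\lambda\le\ell/N$, where
$N$ will be chosen below. In this proof $K$ denotes dyadic cubes with side
length $\lambda$. Put $\gamma=\frac12(1+\frac1s)$, so that $\gamma<1$ and
$s\gamma>1$. A point $x\in Q$ is called {\it bad} if at least one of the
following conditions holds:
\begin{enumerate}
\item $x\in K$ for some $K$ with $\av{\eta}{K}>\frac12$;
\item $g(x,t)>B_1(\ell/t)^\gamma g_Q$ for some $t\in(0,\ell]$.
\end{enumerate}
We choose $B_1=B_1(d,p,\sigma)$ so that the projection of the set of bad
points along each coordinate axis has $(d-1)$-dimensional measure at most
$2\nu\ell^{d-1}/d$.

Let us check that this is possible. If $\av{\eta}{K}>\frac12$, then the
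integral of $|\partial_i\eta|$ over the infinite column through $K$ in the
$i$th direction is at least $\lambda^{d-1}/2$. Hence the projection of the
points satisfying condition 1 has measure at most
$$
2\int|\nabla\eta|\,dx\le2^{d+1}\varepsilon_0\ell^{d-1}=\nu\ell^{d-1}/d.
$$
Let $x$ satisfy condition 2 with $2^{-j-1}\ell<t\le2^{-j}\ell$. Divide $Q$
into $2^{jd}$ equal cubes. The cube $R$ containing $x$ satisfies
$g_R\gtrsim B_12^{j\gamma}g_Q$. By (\ref{pack}), the number of such cubes
is $\lesssim B_1^{-s}2^{j(d-s\gamma)}$. Hence the projection of the points
satisfying condition 2 has measure
$$
\lesssim B_1^{-s}\ell^{d-1}\sum_{j\ge0}2^{j(1-s\gamma)}\lesssim
B_1^{-s}\ell^{d-1},
$$
and it suffices to take $B_1$ large.

Put $Q^-=(1-\nu/d)Q$. We call $K$ {\it good} if it contains a point of
$Q^-$ that is not bad. If $N\ge12d/\nu$, then every good cube satisfies
$5K\subset(1-\frac{\nu}{2d})Q$ and
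\begin{align}
\label{good} \av{\zeta}{K}\ge\tfrac12a\ell,\qquad
g(x,t)\lesssim B(\ell/t)^\gamma a\quad
\text{for }x\in5K,\ \lambda\le t\le\ell.
\end{align}
Therefore $\lambda g_K\lesssim BN^{\gamma-1}z_K$. We fix $N$ so large that
Lemma \ref{small} applies to all good cubes.

Let $S(Q)$ be the union of the sets $S_K$ over good cubes $K$. For
$x\in S_K$, (\ref{good}) and (\ref{zeta}) give
$$
I(x,\ell)=I(x,\lambda)+\int_\lambda^\ell g(x,t)\,dt\lesssim
z_K+Ba\ell\lesssim B\zeta(x).
$$
This proves (\ref{SQ}).

Now let $x$, $y$ be independent random points, uniformly distributed in
$Q$. Join them by the broken line with the vertices
$(y_1,\dots,y_i,x_{i+1},\dots,x_d)$, $0\le i\le d$. The projection of its
$i$th segment along the $i$th axis is a point uniformly distributed on the
face of $Q$. In particular, the broken line meets a given good cube with
probability at most $d(\lambda/\ell)^{d-1}$. Consider the following
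events:
\begin{itemize}
\item $x\notin Q^-$ or $y\notin Q^-$ (probability at most $2\nu$);
\item the broken line contains a bad point (at most $2\nu$);
\item one of the points $x$, $y$ lies in the exceptional set of Lemma
\ref{small} for a good cube that contains this point (at most $6\nu$);
\item the sum of $e_K$ over the good cubes met by the broken line exceeds
$$
E:=\frac d\nu\Big(\frac\lambda\ell\Big)^{d-1}\sum_{K\text{ is good}}e_K
$$
(at most $\nu$, by Chebyshev's inequality).
\end{itemize}
With probability at least $\sigma^2=12\nu$ we have $x,y\in\Omega$,
$f(x)\ge f_Q^+$ and $f(y)\le f_Q^-$. Hence there is such a pair for which
none of the four events occurs.

For this pair, all the cubes $K$ met by the broken line are good. If two
good cubes $K$, $K'$ touch, then $K\subset3K\cap3K'$. Since $6\nu<1$, the
segments $\Delta_K$ and $\Delta_{K'}$ then intersect. It follows that
$$
\omega_Q\le f(x)-f(y)\le E.
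$$
We insert (\ref{ek}) and note that each point lies in at most $6^d$ of the
sets $S_K$. This gives (\ref{omQ}).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
{\bf Step 1. Discretization.} Let ${\cal F}_k$, $k\in\Z$, be finite
families of pairwise disjoint $\varepsilon_0$-permeable cubes such that
$\omega_Q>2^k$ for $Q\in{\cal F}_k$. Suppose that only finitely many of
the families are non-empty. Let ${\cal F}$ be their disjoint union, so
that a cube belonging to several families is counted several times. Put
$$
a_k=2^{k(p'-1)},\qquad a_Q=a_k\ \text{ for }Q\in{\cal F}_k,\qquad
\Sigma=\sum_{Q\in{\cal F}}a_Q^p|Q|.
$$
Note that $a_k^p=2^{kp'}$, and hence $a_Q^p\le a_Q\omega_Q$.

Every compact subset of $\{f^\#>2^k\}$ is covered by finitely many
$\varepsilon_0$-permeable cubes with $\omega_Q>2^k$. By the Vitali
covering lemma, $\|f^\#\|_{p'}^{p'}\lesssim\sup\Sigma$, where the supremum
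is over all choices of the families. It therefore suffices to prove that
\begin{align}
\label{goal} \Sigma^{1/p'}\lesssim C_\delta\|G\|_{p'}+\delta\|f\|_{p'},
\end{align}
and then to replace $\delta$ by a suitable multiple of it. We may assume
that $\Sigma>0$.

{\bf Step 2. The choice of $\zeta$ and $g$.} For $Q\in{\cal F}$ take a
function $\eta_Q$ as in Lemma \ref{rows}. Take also a Lipschitz function
$0\le\phi_Q\le1$ that vanishes outside $Q$, equals $1$ on
$(1-\frac{\nu}{2d})Q$ and satisfies
$|\nabla\phi_Q|\lesssim\ell(Q)^{-1}$. Put
$$
\zeta=\max_{Q\in{\cal F}}a_Q\ell(Q)\phi_Q(1-\eta_Q),\qquad
a=\sum_{Q\in{\cal F}}a_Q{\bf 1}_Q,\qquad g=M_{s_1}(|\nabla\zeta|+a).
$$
The function $\zeta$ is Lipschitz and has compact support in $\Omega$. At
almost every point its gradient coincides with the gradient of one of the
functions under the maximum. Hence $\|\nabla\zeta\|_p^p\lesssim\Sigma$.

Each point lies in at most one cube of each ${\cal F}_k$, and the numbers
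$a_k$ form a geometric progression. Hence $\|a\|_p^p\lesssim\Sigma$. Thus
\begin{align}
\label{gn} \|g\|_p^p\lesssim\Sigma,\qquad a_Q\le g_Q\quad
\text{for }Q\in{\cal F}.
\end{align}

Let ${\cal F}'=\{Q\in{\cal F}:\ g_Q\le Ba_Q\}$. We have
$$
\sum_{Q\in{\cal F}\setminus{\cal F}'}a_Q^p|Q|\le
\sum_ka_k^p\,|\{g>Ba_k\}|\lesssim B^{-p}\|g\|_p^p\lesssim B^{-p}\Sigma.
$$
We fix $B=B(d,p,\sigma)$ so that the left-hand side is at most
$\Sigma/2$. Lemma \ref{rows} applies to each $Q\in{\cal F}'$, with the
number $a_Q$. Multiplying (\ref{omQ}) by $a_Q\ell(Q)$ and summing, we get
\begin{align}
\label{sum} \frac\Sigma2\le\sum_{Q\in{\cal F}'}a_Q\omega_Q|Q|\lesssim
N\int a\,M_sG\,dx+\int_{\{\zeta>0\}}\frac{\Theta}{\zeta}
\sum_{Q\in{\cal F}'}a_Q\ell(Q){\bf 1}_{S(Q)}\,dx.
\end{align}

{\bf Step 3. The overlap of the sets $S(Q)$.} We claim that
\begin{align}
\label{over} \sum_{Q\in{\cal F}'}a_Q\ell(Q){\bf 1}_{S(Q)}(x)\lesssim
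\zeta(x).
\end{align}
Consider only the cubes $Q\in{\cal F}'$ with $x\in S(Q)$, and let $\ell_*$
be their greatest side length. They all contain $x$, so they belong to
different families ${\cal F}_k$. If $t\le\ell(Q)$, then by (\ref{gn})
$$
a_Q\le g_Q\lesssim g(x,\ell(Q))\le g(x,t).
$$
Summing the geometric progression, we obtain
$$
\sum_Qa_Q\ell(Q)=\int_0^{\ell_*}\sum_{Q:\ \ell(Q)\ge t}a_Q\,dt\lesssim
\int_0^{\ell_*}g(x,t)\,dt=I(x,\ell_*).
$$
By (\ref{SQ}), the right-hand side is $\lesssim\zeta(x)$. This proves
(\ref{over}).

The operator $M_s$ is bounded in $L_{p'}$, since $s<p'$. From
(\ref{sum}), (\ref{over}), (\ref{gn}) and Lemma \ref{gstar} we conclude
that
$$
\Sigma\lesssim C_\delta\|G\|_{p'}(\|a\|_p+\|g^*\|_p)+
\delta\|f\|_{p'}\|g\|_p\lesssim
\big(C_\delta\|G\|_{p'}+\delta\|f\|_{p'}\big)\Sigma^{1/p}.
$$
This is (\ref{goal}).
\end{proof}

\section{The proof of the criterion}
\begin{proof}[\bf Proof of Theorem \ref{main}]
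Assertions 1 and 2 are equivalent by the closed range theorem, applied to
the operator $\dv$ from $\Wo^1_p(\Omega)$ into the space of functions in
$L_p(\Omega)$ with zero mean. Assertion 3 is a particular case of
assertion 2.

{\bf Step 1. Assertion 4 implies assertion 1.} Let (\ref{iso}) hold with a
constant $C_1$, and let $f\in L_{p'}(\Omega)$. After subtracting a
constant, we may assume that $0$ is a median of $f$. Then (\ref{iso})
applies to $A_t=\{f>t\}$ for all $t>0$.

Let $0<\beta<\frac12$ and $E_t=\{x\in\Omega:\ |f(x)-t|\le\beta t\}$.
Suppose that an $\varepsilon$-permeable cube $Q$ is $\sigma$-split by
$A_t$. Then $f_Q^-\le t\le f_Q^+$. By (\ref{mid}), either
$\omega_Q>\beta t$ or $|Q\cap E_t|\ge|Q|/4$. Hence
$$
U_{p,\varepsilon,\sigma}(A_t)\subset\{f^\#>\beta t\}\cup
\{M{\bf 1}_{E_t}\ge\tfrac14\},
$$
and the weak type estimate for $M$ gives
$$
|A_t|\lesssim C_1\big(|\{f^\#>\beta t\}|+|E_t|\big).
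$$
We multiply by $p't^{p'-1}$ and integrate over $t>0$:
$$
\|f_+\|_{p'}^{p'}\lesssim C_1\beta^{-p'}\|f^\#\|_{p'}^{p'}+
C_1\big((1-\beta)^{-p'}-(1+\beta)^{-p'}\big)\|f_+\|_{p'}^{p'}.
$$
For small $\beta$ the last term is absorbed by the left-hand side. The
same argument applies to $-f$, and $(-f)^\#=f^\#$. Thus
$\|f\|_{p'}\le C_2\|f^\#\|_{p'}$ with $C_2=C_2(d,p,\sigma,C_1)\ge1$.

Theorem \ref{sharp} with $\delta=1/(2C_2)$ now gives
$\|f\|_{p'}\le2C_2C_\delta\|\nabla f\|_{W^{-1}_{p'}(\Omega)}$. Since
$\|f-\av{f}{\Omega}\|_{p'}\le2\|f\|_{p'}$, we obtain (\ref{necas}).

{\bf Step 2. Assertion 3 implies assertion 4.} Let $0<|A|\le|\Omega|/2$.
Since $U_{p,\varepsilon,\sigma}(A)$ contains
$U:=U_{p,\varepsilon,1/4}(A)$, it suffices to estimate $|U|$ from below.
By (\ref{34}), the open set $U$ is bounded.

Put ${\rm col}(Q)=1$ if $|Q\cap A|>|Q|/2$, and ${\rm col}(Q)=0$ otherwise.
We shall use the following observation.
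\begin{quote}
$(*)$ Let $Q_1\subset Q_2$ and ${\rm int}\,Q_1\not\subset U$. If all the
cubes $Q$ with $Q_1\subset Q\subset Q_2$ are $\varepsilon$-permeable, then
${\rm col}(Q_1)={\rm col}(Q_2)$.
\end{quote}
Indeed, otherwise by continuity some intermediate cube $Q$ satisfies
$|Q\cap A|=|Q|/2$. By (\ref{34}), it is $\frac14$-split by $A$. Then
${\rm int}\,Q_1\subset U$, which is a contradiction.

Apply Theorem \ref{whit} to $U$. Choose constants $c_1$, $c_2$, depending
only on $d$, so that the cubes $W^*=c_1W$ and $W^{**}=c_2W$ have the
following properties. The interior of $W^*$ is not contained in $U$, and
$(W')^*\subset W^{**}$ whenever $W$ meets the support of $\psi_{W'}$.
Define
$$
h(x)=\sum_W{\rm col}(W^*)\psi_W(x)\quad\text{for }x\in U,
$$
$$
h(x)={\rm col}(Q(x,t))\quad\text{for }x\in\Omega\setminus U,\quad
Q(x,t)\subset\Omega.
$$
Every cube contained in $\Omega$ is $\varepsilon$-permeable. So by $(*)$
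the second formula does not depend on $t$. We have $0\le h\le1$, and by
the Lebesgue density theorem $h={\bf 1}_A$ a.e. on $\Omega\setminus U$.

The function $h$ is constant near each point $x\in\Omega\setminus U$. To
see this, fix $Q(x,t)\subset\Omega$. For $y$ close to $x$, the value
$h(y)$ is a convex combination of the colours of small cubes lying in
$Q(x,t)$, and the interiors of these cubes are not contained in $U$. By
$(*)$, all these colours equal ${\rm col}(Q(x,t))$. Thus
$h\in C^\infty(\Omega)$, and $\nabla h=0$ on $\Omega\setminus U$.

By assertion 2 of Lemma \ref{cap} and by $(*)$, there is $c=c(d,p)>0$ such
that $h$ is constant on $W$ whenever $c_p(W^{**})<c\varepsilon$. On each
of the remaining cubes $|\nabla h|\lesssim\ell(W)^{-1}$. For these cubes
and for $u\in C_0^\infty(\Omega;\R^d)$, assertion 3 of Lemma \ref{cap}
gives
$$
\ell(W)^{-1}\int_W|u|\,dx\lesssim
\varepsilon^{-1}|W|\av{|\nabla u|^p}{2W^{**}}^{1/p}\le
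\varepsilon^{-1}\int_WM_p(\nabla u)\,dx.
$$
Summing over $W$ and applying Kolmogorov's inequality, we obtain
\begin{align}
\label{flux} \Big|\int_\Omega h\,\dv u\,dx\Big|\lesssim
\varepsilon^{-1}\int_UM_p(\nabla u)\,dx\lesssim
\varepsilon^{-1}|U|^{1/p'}\|\nabla u\|_p.
\end{align}
By density, (\ref{flux}) holds for all $u\in\Wo^1_p(\Omega)$.

Now let $u$ solve (\ref{div}) with
$$
\varphi={\bf 1}_A-\frac{|A|}{|\Omega\setminus A|}
{\bf 1}_{\Omega\setminus A}.
$$
Then $|\varphi|\le1$ and $\|\varphi\|_p^p\le2|A|$. Since
$|h-{\bf 1}_A|\le{\bf 1}_U$ a.e. in $\Omega$,
$$
|A|-|U|\le\int_\Omega h\varphi\,dx\lesssim
C\varepsilon^{-1}|U|^{1/p'}|A|^{1/p},
$$
where $C$ is the constant in assertion 3. Hence
$|A|\lesssim(1+C/\varepsilon)^{p'}|U|$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor_p}]
By H\"older's inequality, $c_{\tilde p}(Q)\le c_p(Q)$ for $1<\tilde p<p$.
Therefore (\ref{iso}) for $p$ implies (\ref{iso}) for $\tilde p$, with the
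same $\varepsilon$ and $\sigma$. So (\ref{necas}) holds in $L_q(\Omega)$
for all $q\in[p',\infty)$.

Let $v$ be a vector field with $\nabla v\in L_q(\Omega)$, and let
$e_{ij}=\partial_jv_i+\partial_iv_j$. Applying (\ref{necas}) to the
functions $\partial_jv_i-\partial_iv_j$ and using the identity
$\partial_k(\partial_jv_i-\partial_iv_j)=\partial_je_{ik}-\partial_ie_{jk}$,
we obtain Korn's inequality
$\|\nabla v-\av{\nabla v}{\Omega}\|_q\le C\|e\|_q$.

If $p>d$ and $Q\not\subset\Omega$, then $c_p(Q)\gtrsim1$ by Morrey's
inequality. For small $\varepsilon$, the $\varepsilon$-permeable cubes are
thus exactly the cubes contained in $\Omega$. Such cubes are permeable for
every exponent, so (\ref{iso}) for $p$ implies (\ref{iso}) for all
exponents.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor_lip}]
Let $\Omega$ satisfy (\ref{necas}), let $\Phi$ be a bi-Lipschitz
homeomorphism of $\R^d$, and put $\Omega'=\Phi(\Omega)$. In this proof the
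constants may depend on $\Phi$. Let $A'\subset\Omega'$,
$|A'|\le|\Omega'|/2$, and $A=\Phi^{-1}(A')$. Then
$|A'|\lesssim\min\{|A|,|\Omega\setminus A|\}$. The sets $A$ and
$\Omega\setminus A$ split the same cubes. So Theorem \ref{main} gives, for
each small $\varepsilon$,
\begin{align}
\label{AU} |A'|\underset{\varepsilon,\Omega}{\lesssim}
|U_{p,\varepsilon,1/4}(A)|.
\end{align}

Let an $\varepsilon$-permeable cube $Q$ be $\frac14$-split by $A$, and let
$Q^-$ be the concentric cube with $|Q^-|=\frac78|Q|$. For $x\in Q^-$ put
$K_x=Q(\Phi(x),c\ell(Q))$, where $c=c(d,\Phi)$ is so small that
$2K_x\subset\Phi(Q)$. Multiplying $\eta\circ\Phi^{-1}$ by a cut-off
function, as in Lemma \ref{cap}, we see that $K_x$ is
$C\varepsilon$-permeable with respect to $\Omega'$, where $C=C(d,p,\Phi)$.

Boundedly many cubes $K_x$ cover $\Phi(Q^-)$. Hence there is
$\sigma=\sigma(d,\Phi)\in(0,\frac14]$ for which both closed sets
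$$
\{x\in Q^-:\ |K_x\cap A'|\ge\sigma|K_x|\},\qquad
\{x\in Q^-:\ |K_x\cap(\Omega'\setminus A')|\ge\sigma|K_x|\}
$$
are non-empty. Choose $\varepsilon$ with
$C\varepsilon\le\varepsilon_0(\sigma)$. By (\ref{34}), the two sets cover
$Q^-$. Since $Q^-$ is connected, they intersect.

Thus $\Phi(Q)$ contains a $C\varepsilon$-permeable cube that is
$\sigma$-split by $A'$ and has measure $\gtrsim|Q|$. The Vitali covering
lemma and (\ref{AU}) give (\ref{iso}) for $\Omega'$, and Theorem
\ref{main} applies.
\end{proof}

We finish by showing that Corollary \ref{cor_p} cannot be improved. Let
$1<p_0\le d$, and let $\Gamma\subset(0,1)^d$ be an $h$-set with
$h(t)=t^{d-p_0}$. This means that $\Gamma$ is a compact Ahlfors regular
set of dimension $d-p_0$; for $p_0=d$ we take a point. The set $\Gamma$
has zero $p$-capacity if and only if $p\le p_0$
\cite[Section 5.1]{ah}.

In an open cube $\Omega_0$ choose disjoint cubes $K_j$, $j\ge1$, that
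converge to a point of $\partial\Omega_0$. Divide $K_j$ into $j^d$ equal
cells, and remove the corresponding homothetic copy of $\Gamma$ from each
cell. The removed set is relatively closed in $\Omega_0$ and has dimension
less than $d-1$, so its complement $\Omega$ in $\Omega_0$ is a domain.

If $p\le p_0$, then the removed set has zero $p$-capacity. Hence
$\Wo^1_p(\Omega)=\Wo^1_p(\Omega_0)$, and (\ref{div}) is solvable by
Theorem \ref{bog}.

If $p>p_0$, then $c_p(Q)$ is bounded from below on the cells. Summing
assertion 3 of Lemma \ref{cap} over the cells, we get
$$
\int_{K_j}|u|\,dx\underset{\Gamma}{\lesssim}
j^{-1}\ell(K_j)|K_j|^{1/p'}\|\nabla u\|_p,\qquad u\in\Wo^1_p(\Omega).
$$
Fix a non-zero function in $C_0^\infty((0,1)^d)$ with zero mean, and let
$f_j$ be its copy rescaled to $K_j$. Then
$\|\nabla f_j\|_{W^{-1}_{p'}(\Omega)}=O(j^{-1})\|f_j\|_{p'}$, and
(\ref{necas}) fails. So the set of admissible exponents for $\Omega$ is
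$(1,p_0]$. The same functions $f_j$ show that (\ref{ip}) fails on $\Omega$
for every exponent.

\begin{thebibliography}{99}
\bibitem{ad_book} G. Acosta, R.G. Dur\'an, {\it Divergence Operator and
Related Inequalities}. Springer, New York, 2017.
\bibitem{adm} G. Acosta, R.G. Dur\'an, M.A. Muschietti, ``Solutions of the
divergence operator on John domains'', {\it Adv. Math.}, {\bf 206} (2006),
373--401.
\bibitem{ah} D.R. Adams, L.I. Hedberg, {\it Function Spaces and Potential
Theory}. Springer, Berlin, 1996.
\bibitem{allaire} G. Allaire, ``Homogenization of the Navier -- Stokes
equations in open sets perforated with tiny holes. I, II'', {\it Arch.
Rational Mech. Anal.}, {\bf 113} (1991), 209--259, 261--298.
\bibitem{bog} M.E. Bogovskii, ``Solution of the first boundary value
problem for the equation of continuity of an incompressible medium'',
{\it Dokl. Akad. Nauk SSSR}, {\bf 248} (1979), 1037--1040.
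\bibitem{cr} R.R. Coifman, R. Rochberg, ``Another characterization of
BMO'', {\it Proc. Amer. Math. Soc.}, {\bf 79} (1980), 249--254.
\bibitem{cd} M. Costabel, M. Dauge, ``On the inequalities of
Babu\v{s}ka -- Aziz, Friedrichs and Horgan -- Payne'', {\it Arch. Ration.
Mech. Anal.}, {\bf 217} (2015), 873--898.
\bibitem{dfl} L. Diening, E. Feireisl, Y. Lu, ``The inverse of the
divergence operator on perforated domains with applications to
homogenization problems for the compressible Navier -- Stokes system'',
{\it ESAIM Control Optim. Calc. Var.}, {\bf 23} (2017), 851--868.
\bibitem{drs} L. Diening, M. R\r{u}\v{z}i\v{c}ka, K. Schumacher, ``A
decomposition technique for John domains'', {\it Ann. Acad. Sci. Fenn.
Math.}, {\bf 35} (2010), 87--114.
\bibitem{duran} R.G. Dur\'an, ``An elementary proof of the continuity from
$L^2_0(\Omega)$ to $H^1_0(\Omega)^n$ of Bogovskii's right inverse of the
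divergence'', {\it Rev. Un. Mat. Argentina}, {\bf 53} (2012), 59--78.
\bibitem{dmrt} R.G. Dur\'an, M.A. Muschietti, E. Russ, P. Tchamitchian,
``Divergence operator and Poincar\'e inequalities on arbitrary bounded
domains'', {\it Complex Var. Elliptic Equ.}, {\bf 55} (2010), 795--816.
\bibitem{fried} K.O. Friedrichs, ``On certain inequalities and
characteristic value problems for analytic functions and for functions of
two variables'', {\it Trans. Amer. Math. Soc.}, {\bf 41} (1937), 321--364.
\bibitem{hurri} R. Hurri-Syrj\"anen, ``An improved Poincar\'e
inequality'', {\it Proc. Amer. Math. Soc.}, {\bf 120} (1994), 213--222.
\bibitem{jkk} R. Jiang, A. Kauranen, P. Koskela, ``Solvability of the
divergence equation implies John via Poincar\'e inequality'',
{\it Nonlinear Anal.}, {\bf 101} (2014), 80--88.
\bibitem{lewis} J.L. Lewis, ``Uniformly fat sets'', {\it Trans. Amer.
Math. Soc.}, {\bf 308} (1988), 177--196.
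\bibitem{mazya} V.G. Maz'ya, {\it Sobolev Spaces with Applications to
Elliptic Partial Differential Equations}. Springer, Heidelberg, 2011.
\bibitem{necas} J. Ne\v{c}as, ``Sur les normes \'equivalentes dans
$W_p^{(k)}(\Omega)$ et sur la coercitivit\'e des formes formellement
positives'', in {\it \'Equations aux d\'eriv\'ees partielles}, Presses
Univ. Montr\'eal, 1966, 102--128.
\bibitem{stein} E.M. Stein, {\it Singular Integrals and Differentiability
Properties of Functions}. Princeton Univ. Press, 1970.
\bibitem{strom} J.-O. Str\"omberg, ``Bounded mean oscillation with Orlicz
norms and duality of Hardy spaces'', {\it Indiana Univ. Math. J.},
{\bf 28} (1979), 511--544.
\bibitem{vas} A.A. Vasil'eva, ``An embedding theorem for weighted Sobolev
classes on a John domain: case of weights that are functions of a distance
to a certain $h$-set'', arXiv:1305.2497.
\end{thebibliography}

\end{document}
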